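\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Cb}{\mathcal{C}^\bullet}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
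\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global fields are determined by their Galois cochain algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a global field containing a primitive $p$-th root of unity is determined by the quasi-isomorphism class of the differential graded $\F_p$-algebra of continuous cochains of its absolute Galois group. For $p=2$ this applies to every global field of characteristic different from two. The key step is to show that every isomorphism between the completed group algebras of the maximal pro-$p$ Galois groups of two global fields is conjugate to an isomorphism of groups. We then recover the field from the group.
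\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number and let $G_F$ be the absolute Galois group of a field $F$. The continuous cochains $\Cb(G_F,\F_p)$ form a differential graded algebra under the cup product. The norm residue theorem describes its cohomology, and one would like to know what else the cochains know about $F$. Hopkins and Wickelgren proved that triple Massey products modulo $2$ vanish over local and global fields, and they asked in \cite[Question 1.4]{HW} whether $\Cb(G_F,\F_2)$ is formal, so that it would know nothing else. Counterexamples are due to Positselski for local fields \cite{Po}, to Harpaz--Wittenberg for $\Q$ \cite[Example A.15]{GMT}, and to Merkurjev--Scavia at all primes \cite{MS}.

P\'al and Quick then measured the failure of formality one operation at a time. They proved that pro-$2$ Demushkin groups are $A_3$-formal \cite{PQ2}, treated odd primes in \cite{PQodd}, and found the first obstruction for every Demushkin group in \cite{PQalg}. In \cite{PQweak} they showed that number fields without $\mu_p$ are never $A_3$-formal. These results locate the first point at which cochains and cohomology part ways. They leave open how much information the higher operations carry altogether. We show that for a global field they carry all of it.

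\subsection{Global fields and the main result}

A global field is a finite extension of $\Q$ or of $\F_\ell(t)$ for a prime $\ell$.

\begin{theorem}\label{thm:main}
Let $K$ and $L$ be global fields containing a primitive $p$-th root of unity. Then $\Cb(G_K,\F_p)$ and $\Cb(G_L,\F_p)$ are quasi-isomorphic as differential graded algebras if and only if $K$ and $L$ are isomorphic.
\end{theorem}

The cohomology ring is a much coarser invariant. Witt equivalent fields have isomorphic mod $2$ cohomology rings. The quadratic number fields fall into seven Witt classes \cite{Carpenter}, and the global function fields of odd characteristic into two \cite{PSCL}. This gives the following contrast.

\begin{corollary}
The quadratic number fields have at most seven mod $2$ Galois cohomology rings up to isomorphism, and the global function fields of odd characteristic have at most two. No two non-isomorphic fields among them have quasi-isomorphic mod $2$ cochain algebras.
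\end{corollary}

Let $K(p)$ be the maximal pro-$p$ extension of $K$, and put $G_K(p)=\Gal(K(p)/K)$. Theorem \ref{thm:main} is the combination of the next two results. The first makes no assumption on roots of unity.

\begin{theorem}\label{thm:algebra}
Let $K$ and $L$ be global fields of characteristic different from $p$. Every isomorphism of topological algebras
\[
\F_p[\![G_K(p)]\!]\longrightarrow\F_p[\![G_L(p)]\!]
\]
is the composite of an inner automorphism and an isomorphism induced by an isomorphism of groups. If $\Cb(G_K,\F_p)$ and $\Cb(G_L,\F_p)$ are quasi-isomorphic, then $G_K(p)\cong G_L(p)$.
\end{theorem}

\begin{theorem}\label{thm:anabelian}
Let $K$ and $L$ be global fields containing a primitive $p$-th root of unity, and let $\alpha\colon G_K(p)\to G_L(p)$ be an isomorphism of profinite groups. There is a unique isomorphism of fields $\Theta\colon K(p)\to L(p)$ with $\alpha(g)=\Theta g\Theta^{-1}$ for all $g$. In particular, $\Theta(K)=L$.
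\end{theorem}

Thus even the isomorphisms of the completed group algebras come from isomorphisms of fields, up to conjugation. We do not know whether the assumption on roots of unity can be removed from Theorems \ref{thm:main} and \ref{thm:anabelian}.

\subsection{Relation to Massey vanishing and to the Neukirch--Uchida theorem}

Min\'a\v c and T\^an conjectured that Massey products of degree one classes in Galois cohomology vanish whenever they are defined \cite{MT}. Harpaz and Wittenberg proved this for number fields \cite{HaWi}. So for a number field containing $\mu_p$, every such Massey product contains zero, and yet the higher operations, taken together, determine the field.

P\'al and Quick proved in \cite{PQalg} that a pro-$p$ group is determined by its cochains with their augmented $E_2$-structure, which encodes the coproduct of the group algebra. Theorem \ref{thm:algebra} says that the associative structure suffices for global fields. This is not a general fact about pro-$p$ groups: there are non-isomorphic finite $2$-groups with isomorphic group algebras over $\F_2$ \cite{GMR}.

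For the full absolute Galois group, Theorem \ref{thm:anabelian} is the theorem of Neukirch and Uchida \cite{Neukirch,Uchida1,Uchida2}. The closest refinements that we know in the literature use much larger quotients than $G_K(p)$. Karshon--Shusterman \cite{KS} use the maximal pro-$p$ extension of $K(\mu_\infty)$ for number fields. Sa\"idi--Tamagawa \cite{ST} use geometrically pro-$\Sigma$ quotients for function fields, where $\Sigma$ omits only a small set of primes. In the opposite direction, Koymans--Pagano \cite{KP} showed that the two-step nilpotent quotient does not determine a number field. Since the cochains see only $G_K(p)$, we give a complete proof of Theorem \ref{thm:anabelian}.

\begin{remark}
For $p=2$, Theorem \ref{thm:anabelian} is incompatible with the existence of non-isomorphic number fields with isomorphic pronilpotent Galois groups, which was announced in the preprint \cite{GM}. The isomorphisms of abelianised Galois groups that arise from integral Gassmann triples mix the primes above a split rational prime. By Proposition \ref{prop:local} they cannot lift to the pro-$2$ groups.
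\end{remark}

\subsection{Outline of the proof}

The bar construction recovers $\Lambda=\F_p[\![G_K(p)]\!]$ from the cochains. The new idea in Theorem \ref{thm:algebra} is to find the group elements in $\Lambda$ by the Krull--Schmidt theorem. For a finite quotient $B$ of $\Lambda$, the modules $B/(g-1)B$ with $g\in G_K(p)$ are exactly the indecomposable modules which occur infinitely often in $\Ext^2_\Lambda(\F_p,B)$. This determines each $g-1$ up to units on both sides. An argument with linear spaces of matrices then shows that a single conjugation works for all $g$.

For Theorem \ref{thm:anabelian}, Neukirch's method gives a bijection of places. It identifies Frobenius elements only up to $p$-adic powers, so it does not give the norms of the places. For number fields we recover residue characteristics from Hecke characters and a transcendence theorem of Waldschmidt. For function fields we recover the Frobenius elements from hypergeometric sheaves and Lafforgue's theorem.

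For function fields a second problem remains, because $G_K(p)$ does not see the prime-to-$p$ part of the Jacobian. We recover linear equivalence, up to a finite ambiguity, from $L$-functions reduced modulo the characteristic. The use of Hasse--Witt invariants and of Raynaud's theta divisor for anabelian purposes goes back to Tamagawa \cite{Tamagawa}. A theorem of Carlitz and McConnel then produces the addition of the field.

\subsection{Contents}

Section \ref{sec:algebra} contains the proof of Theorem \ref{thm:algebra}. In Section \ref{sec:local} we compare decomposition groups. Theorem \ref{thm:anabelian} is proved for number fields in Section \ref{sec:number}, and for function fields in Sections \ref{sec:frob}, \ref{sec:linear} and \ref{sec:field}.

\section{Cochains and completed group algebras}\label{sec:algebra}

In this section $K$ is any global field of characteristic different from $p$. We write $G=G_K(p)$ and $\Lambda=\F_p[\![G]\!]$. The ring $\Lambda$ is local with residue field $\F_p$.

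\subsection{The bar construction}

The first lemma is well known; see \cite{Po} and \cite[Section 7]{PQalg}.

\begin{lemma}\label{lem:bar}
Inflation $H^i(G,B)\to H^i(G_K,B)$ is bijective for every finite discrete $\Lambda$-module $B$. The quasi-isomorphism class of $\Cb(G_K,\F_p)$ determines the topological algebra $\Lambda$.
\end{lemma}

\begin{proof}
The field $K(p)$ has no cyclic extension of degree $p$. It contains the cyclotomic $\Z_p$-extension of $K$ and has no real place if $p=2$, so its $p$-cohomological dimension is at most one \cite[II.3.3]{Serre}. The Hochschild--Serre spectral sequence gives the first assertion.

Hence $\Cb(G_K,\F_p)$ is quasi-isomorphic to the cobar construction of the conilpotent coalgebra $C$ of continuous functions $G\to\F_p$. Therefore $C$ is the zeroth cohomology of the bar construction of the minimal model. Isomorphisms of minimal models respect the augmentation for reasons of degree. Finally, $\Lambda$ is the dual of $C$.
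\end{proof}

\subsection{Cyclic modules}

Let $B$ be the quotient of $\Lambda$ by a proper open two-sided ideal. Let $\cS$ be a finite set of isomorphism classes of finite indecomposable right $B$-modules. We say that a right $B$-module \emph{has type $\cS$} if it is the direct sum of a finite module and a countably infinite number of copies of each member of $\cS$. By the Krull--Schmidt--Azumaya theorem, a module has at most one type.

\begin{lemma}\label{lem:type}
Let $N\to P$ be a homomorphism with finite kernel and cokernel. If $P$ has type $\cS$, then so does $N$.
\end{lemma}

\begin{proof}
It suffices to treat the kernel of a map $P\to F$ and an extension of $P$ by $F$, where $F$ is finite. Write $P=P_0\oplus\bigoplus_{i\ge1}P_i$ with $P_0$ finite and the other $P_i$ taken from a fixed set of representatives for $\cS$. The map, or the extension class, has components in the finite groups $\Hom(P_i,F)$, or $\Ext^1(P_i,F)$.

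Sort the indices $i\ge 1$ according to the module $P_i$ and this component. There are finitely many classes. In each class choose an index $i_0$, and for every other index $i$ of the class replace $P_i$ by $\{(x,-x)\}\subset P_i\oplus P_{i_0}$. This gives a new decomposition of $P$ in which almost all components are zero. The assertion follows.
\end{proof}

\begin{proposition}\label{prop:cyclic}
The right $B$-module $\Ext^2_\Lambda(\F_p,B)$ has type
\[
\{B/(g-1)B : g\in G\}.
\]
\end{proposition}

\begin{proof}
The listed modules are cyclic over a local ring, hence indecomposable. By Lemma \ref{lem:bar} we have $\Ext^2_\Lambda(\F_p,B)=H^2(G_K,B)$. By Poitou--Tate duality \cite[Section 8.6]{NSW}, the map
\[
H^2(G_K,B)\longrightarrow\bigoplus_v H^2(G_{K_v},B)
\]
has finite kernel and cokernel. All summands on the right are finite.

Let $v$ be a finite place at which $B$ is unramified, with Frobenius element $\sigma_v$. By local duality, $H^2(G_{K_v},B)$ is $B/(\sigma_v-1)B$ if $\mu_p\subset K_v$, and is zero otherwise. The fields $K(\mu_p)$ and $K(p)$ are linearly disjoint over $K$. By Chebotarev's theorem, each $B/(g-1)B$ therefore occurs infinitely often. Now apply Lemma \ref{lem:type}.
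\end{proof}

\subsection{Conjugacy of group bases}

\begin{proposition}\label{prop:conj}
Let $G$ and $H$ be pro-$p$ groups and suppose that $\Lambda=\F_p[\![G]\!]=\F_p[\![H]\!]$. Assume:
\begin{enumerate}
\item[(a)] For every $g\in G$ there is $h\in H$ with $g-1\in\Lambda^\times(h-1)\Lambda^\times$, and the same holds with $G$ and $H$ interchanged.
\item[(b)] For every open normal subgroup $V$ of $H$, the $\F_p[H/V]$-module $\overline V=V/V^p[V,V]$ contains free submodules of arbitrarily large rank.
\end{enumerate}
Then $G=xHx^{-1}$ for some $x\in\Lambda^\times$.
\end{proposition}

\begin{proof}
Fix $V$, put $R=\F_p[H/V]=\Lambda/\fa$, and let $n=\dim R$. We let $\Lambda$ act on $R$ by left multiplication. Let $\cD\subset\End_{\F_p}(R)$ be the algebra of diagonal matrices in the basis $H/V$.

For $\psi\in H^1(V,\F_p)$, let $M_\psi$ be the $H$-module induced from the character $1+\epsilon\psi$ with values in $\F_p[\epsilon]/(\epsilon^2)$. Both $M_\psi/\epsilon M_\psi$ and $\epsilon M_\psi$ are canonically $R$. So an element $z\in\fa$ induces a map $A_\psi(z)\in\End_{\F_p}(R)$ from the first to the second. We have
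\[
A_\psi(xzy)=xA_\psi(z)y\quad(x,y\in\Lambda),\qquad A_\psi(\fa^2)=0 .
\]
For $h\in V$, the matrix $A_\psi(h-1)$ is diagonal with entries $\psi(c^{-1}hc)$, $c\in H/V$. The elements $h-1$ generate $\fa$ topologically, so $A_\psi(z)$ is linear in $\psi$.

Let $U=G\cap(1+\fa)$. For $g\in U$ consider the linear map
\[
T_g\colon H^1(V,\F_p)\to\End_{\F_p}(R),\qquad\psi\mapsto A_\psi(g-1).
\]
Then $T_{gg'}=T_g+T_{g'}$. Write $g-1=x(h-1)y$ as in (a). Then $h\in V$ and $\im T_g\subset x\cD y$. The kernel of $T_g$ is the annihilator of the submodule $W_g\subset\overline V$ generated by $h$. In particular, every $T_g$ has rank at most $n$. We call $g$ \emph{full} if the rank is $n$. This means that $W_g$ is free, and then $\im T_g=x\cD y$.

Suppose that $g$ and $g'$ are full and $W_g\cap W_{g'}=0$. Then $\ker T_g+\ker T_{g'}$ is all of $H^1(V,\F_p)$, so
\[
\im T_{gg'}=\im T_g+\im T_{g'} .
\]
The left side has dimension at most $n$. Hence $\im T_g=\im T_{g'}$.

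Every finite submodule of $\overline V$ meets some free cyclic submodule trivially. Indeed, by (b) we can choose a free cyclic submodule whose one-dimensional socle lies outside the given submodule. By the second half of (a), every cyclic submodule has the form $W_g$. So full elements exist, and any two of them can be compared with a third as above. Thus all full elements have the same image $\cE=x\cD y$.

Conjugation by $G$ preserves fullness, and hence preserves $\cE$. It then preserves the algebra $\{c: c\cE\subset\cE\}=x\cD x^{-1}$. So $x^{-1}Gx$ normalises $\cD$ and acts on $R$ by monomial matrices. Applying these matrices to $1\in R$ and using the augmentation, we get $x^{-1}Gx\subset H+\fa$.

The units $x$ with this property form a non-empty closed set, which shrinks with $V$. By compactness there is an $x$ with $x^{-1}Gx\subset H$. Equality holds because $G$ spans a dense subspace of $\Lambda$.
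\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algebra}]
Identify the two algebras with $\Lambda$, and put $G=G_K(p)$ and $H=G_L(p)$. Let $g\in G$, and let $B$ be a finite quotient of $\Lambda$. By Proposition \ref{prop:cyclic} for $K$ and for $L$, there is $h\in H$ with $B/(g-1)B\cong B/(h-1)B$. Since $B$ is local, this means that $(g-1)B=x(h-1)B$ for a unit $x$. Two generators of a principal right ideal in a local ring differ by a unit, so $g-1\in B^\times(h-1)B^\times$. Compactness and symmetry give condition (a).

For (b), let $M$ be the fixed field of $V$. Choose finite places $v_1,\dots,v_r$ of $L$ which split completely in $M$. By the Grunwald--Wang theorem, $H^1(V,\F_p)$ maps onto the product of the groups $H^1(G_{M_w},\F_p)$ for $w$ above the $v_i$. Choose in $V$ one Frobenius element above each $v_i$. The conjugates of these elements under $H/V$ are then linearly independent in $\overline V$, and span a free module of rank $r$.

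Proposition \ref{prop:conj} gives the first assertion. The second follows from Lemma \ref{lem:bar}.
\end{proof}

\section{Decomposition groups and logarithms}\label{sec:local}

From now on $K$, $L$ and $\alpha$ are as in Theorem \ref{thm:anabelian}. If $M\subset K(p)$ is an extension of $K$, we write $M'\subset L(p)$ for the field which corresponds to it under $\alpha$. For finite $M/K$, the restriction of $\alpha$ is an isomorphism $G_M(p)\to G_{M'}(p)$. Places are non-archimedean unless we say otherwise. A place is \emph{tame} if its residue characteristic is not $p$.

\subsection{The bijection of places}

The following argument is Neukirch's \cite{Neukirch}, adapted to pro-$p$ groups. We write $G_v$ for the decomposition group of a place $v$ of $K(p)$ or $L(p)$.

\begin{proposition}\label{prop:local}
There is a unique bijection $\phi$ from the places of $K(p)$ to those of $L(p)$ with $\alpha(G_v)=G_{\phi v}$. It preserves tame places, and $\alpha$ preserves their inertia groups. The isomorphism $\alpha$ is compatible with the $p$-adic cyclotomic characters. The field $K$ is a number field if and only if $L$ is.
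\end{proposition}

\begin{proof}
Every element of $K(p)$ is a $p$-th power. By approximation and Kummer theory, $G_v$ is the Galois group of the maximal pro-$p$ extension of the local field $K_v$. It is an infinite Demushkin group, of rank two if $v$ is tame and of rank at least three otherwise \cite[Section 7.5]{NSW}. Its closed subgroups of infinite index are free \cite[I.4.5]{Serre}.

We claim that $G_{v_1}\cap G_{v_2}=1$ for $v_1\ne v_2$. Let $F$ be the fixed field of the intersection. Both places extend uniquely from $F$ to $K(p)$, so they are distinct on $F$. For the same reason, an element of $F$ which is close to $1$ at one of them is a $p$-th power in $F$. By weak approximation, every element of $F^\times$ is a product of two such elements. Hence $F=K(p)$.

Now let $D=\alpha(G_v)$, with fixed field $F\subset L(p)$. A non-zero class in $H^2(D,\mu_p)$ gives a non-zero class in the Brauer group of $F$. It is defined over a finite extension of $L$ in $F$. Over every larger finite extension in $F$, the set of places where it is non-trivial is finite and non-empty, by the Hasse principle. Passing to the inverse limit, we find a possibly archimedean place $w$ of $L(p)$ with $H^2(D\cap G_w,\F_p)\ne0$.

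So $D\cap G_w$ is open in $D$, and $w$ is not archimedean. For $d\in D$, the group $G_w\cap G_{dw}$ is then non-trivial, whence $dw=w$. Thus $D\subset G_w$. The same argument for $\alpha^{-1}$, together with the claim, gives equality.

The rank of $G_v$ detects whether $v$ is tame, and only number fields have other places. For tame $v$, the inertia group is the preimage of the torsion subgroup of $G_v^{\mathrm{ab}}$, and $G_v$ acts on it by the cyclotomic character. The tame decomposition groups generate $G_K(p)$ topologically. This proves the remaining assertions.
\end{proof}

The map $\phi$ is equivariant, so it induces a bijection between the places of $M$ and of $M'$ for every $M$. Let $v$ be a tame place of $K$, and put $w=\phi v$. Modulo inertia, the Frobenius elements satisfy
\begin{equation}\label{eq:u}
\alpha(\sigma_v)=\sigma_w^{u_v}\quad\text{for a unique } u_v\in\Z_p^\times .
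\end{equation}
The exponent $u_v$ does not change if we replace $v$ by a place above it in a finite extension inside $K(p)$. Applying the cyclotomic character gives $\mathrm{N}v=(\mathrm{N}w)^{u_v}$, where $\mathrm{N}v$ is the order of the residue field.

\subsection{A transcendence theorem}

We fix an embedding $\Qb\subset\Qb_p$, and write $\log$ for the $p$-adic logarithm on units. The following is a consequence of Waldschmidt's theorem on exponentials in several variables \cite{Waldschmidt}, in the form given by Emsalem \cite{Emsalem}. The case $d=2$ follows already from the $p$-adic six exponentials theorem.

\begin{theorem}[Waldschmidt]\label{thm:wald}
Let $b_1,\dots,b_d\in\Qb_p$ be linearly independent over $\Q$. The tuples $(z_1,\dots,z_d)$ of algebraic numbers with $|z_j|_p=1$ and $\sum_j b_j\log z_j=0$ form a group of finite rank.
\end{theorem}

\section{Number fields}\label{sec:number}

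In this section we prove Theorem \ref{thm:anabelian} when $K$ and $L$ are number fields. We regard $K(p)$ and $L(p)$ as subfields of $\Qb$. Let $K_0=\Q(\mu_p)$ if $p$ is odd, and $K_0=\Q(\sqrt{-1})$ if $p=2$.

\subsection{Residue characteristics}

\begin{proposition}\label{prop:reschar}
Assume that $K$ and $L$ contain $K_0$. Let $\ell$ be a rational prime which splits completely in $K_0$. If a place $v$ of $K$ lies above $\ell$, then so does $\phi v$.
\end{proposition}

\begin{proof}
Let $R$ be either $\Q$ or a real cyclic field of degree $p$ in which $p$ and $\ell$ split completely. There are infinitely many such fields: take subfields of $\Q(\mu_r)$ for primes $r$ which split in $\Q(\mu_{4p},p^{1/p},\ell^{1/p})$. Put $F=K_0R$, and let $\mathfrak P$ be the place of $F$ given by $F\subset\Qb_p$.

The field $F$ is a CM field, and complex conjugation fixes each of its $p$-adic places. So $x/\bar x$ is a root of unity whenever $x\in F^\times$ is a unit outside $p$. By class field theory, there is a continuous homomorphism $\psi_F\colon G_F\to\Qb_p$ with the following local components. At $\mathfrak P$ the component is $x\mapsto\log(x/\bar x)$. At the other $p$-adic places it is zero. At a prime $\mathfrak q\nmid p$ with $\mathfrak q^h=(\pi)$, it is unramified and takes the value $-h^{-1}\log(\pi/\bar\pi)$ on a uniformiser.

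Let $M=KR\subset K(p)$. We restrict $\psi_F$ to $G_M$ and transport it by $\alpha$ to a character $\psi_F'$ of $G_{M'}$. The $p$-adic places of $K$ split completely in $M$. On each $p$-adic decomposition group, $\psi_F$ is either zero or equal to $\psi_{K_0}$. By Proposition \ref{prop:local}, the same statements hold for $M'/L$, $\psi'_F$ and $\psi_{K_0}'$. On the units of a $p$-adic completion of $L$, the character $\psi'_{K_0}$ has the form $\sum_\eta a_\eta\log\eta(x)$, where $\eta$ runs over the embeddings of the completion into $\Qb_p$. The finitely many numbers $a_\eta\in\Qb_p$ obtained in this way do not depend on $R$.

Let $\tilde v$ be a place of $M$ above $v$, and let $\ell'\neq p$ be the residue characteristic of $\phi v$. The character $\psi_F'$ is unramified at tame places, because it has torsion-free image. We apply the reciprocity law to a generator of a power of $\phi\tilde v$. It shows that a non-zero integer multiple of $\psi_F'(\sigma_{\phi\tilde v})$ equals $\sum_\eta a_\eta\log y_\eta$, where the $y_\eta$ are algebraic numbers which are units outside $\ell'$.

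On the other hand, $\psi_F(\sigma_{\tilde v})$ is a non-zero rational multiple of $\log y_F$. Here $y_F=\pi/\bar\pi$, and $\pi$ generates a power of the prime $\mathfrak q$ of $F$ below $\tilde v$. By \eqref{eq:u}, after replacing the $y_\eta$ by powers, we get
\[
m_F\log y_F=\sum_\eta u_va_\eta\log y_\eta\qquad\text{for an integer } m_F\ne0 .
\]
Choose a $\Q$-basis $b_1=1,b_2,\dots,b_d$ of the span of $1$ and the numbers $u_va_\eta$. The relation becomes $\sum_jb_j\log z_{F,j}=0$, where $z_{F,1}$ is a non-zero power of $y_F$ times a unit outside $\ell'$. By Theorem \ref{thm:wald}, the numbers $z_{F,1}$ generate a group of finite rank as $R$ varies.

Suppose that $\ell'\ne\ell$. The valuations of $z_{F,1}$ define a function on the set of places of $\Qb$ above $\ell$, which is a non-zero multiple of the function given by $\mathfrak q-\bar{\mathfrak q}$. Since $\ell$ splits completely in $F$, the stabiliser of this function in $G_\Q$ is $G_F$. The functions span a finite-dimensional space, so one open subgroup of $G_\Q$ fixes them all. This is impossible for infinitely many fields $F$.
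\end{proof}

\subsection{Construction of the isomorphism}

The last step uses monomial representations, in the manner of \cite{Uchida1} and \cite{CSLMS}.

\begin{proof}[Proof of Theorem \ref{thm:anabelian} for number fields]
Let $M/K$ be a finite Galois extension in $K(p)$ such that $M$ and $M'$ contain $K_0$. Let $M_1\subset K(p)$ be a finite extension of $M$. We apply Proposition \ref{prop:reschar} to $\alpha$ and $\alpha^{-1}$. It shows that $M_1$ and $M_1'$ have the same number of places above each prime which splits completely in $K_0$.

By Chebotarev's theorem, every element of $G_{K_0}$ has the same number of orbits on $\Hom(M_1,\Qb)$ as on $\Hom(M_1',\Qb)$. These numbers, for all powers of an element, determine its number of fixed points. Hence the two permutation representations of $G_{K_0}$ are isomorphic. In particular, $M$ and $M'$ have the same Galois closure $N$ over $\Q$. We call a place of $M$ \emph{split} if its residue characteristic splits completely in $N$.

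Let $v_0,\dots,v_r$ be split places with distinct residue characteristics $\ell_0,\dots,\ell_r$. We claim that there is an isomorphism $\tau\colon M\to M'$ with $\tau v_i=\phi v_i$ for all $i$. Choose $a\in M^\times$ with valuation $1$ at each $v_i$ and valuation $0$ at the other places above the $\ell_i$. Put $M_1=M(a^{1/p})$ and write $M_1'=M'(a'^{1/p})$. Since $\alpha$ preserves tame inertia, $\phi v_i$ is the only place above $\ell_i$ where the valuation of $a'$ is prime to $p$.

The permutation representation of $G_N$ attached to $M_1$ is the sum of the Kummer characters of the elements $\tau(a)^j$, for $\tau\in\Hom(M,N)$ and $0\le j<p$. The one attached to $M_1'$ contains the Kummer character of $a'$. So $a'\equiv\tau(a)^j$ modulo $N^{\times p}$ for some $\tau$ and $j$. Hence the places of $N$ above $\tau v_i$ are exactly those above $\phi v_i$. The stabiliser of this set in $\Gal(N/\Q)$ equals both $\Gal(N/\tau M)$ and $\Gal(N/M')$. This proves the claim.

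There are only finitely many isomorphisms $M\to M'$. If each of them disagreed with $\phi$ at infinitely many split places, we could choose one such place for each, with distinct residue characteristics, and contradict the claim. So some isomorphism $\Theta_M$ agrees with $\phi$ at almost all split places.

An embedding of one number field into another is determined by the restriction along it of a single place above a completely split prime. It follows that $\Theta_M$ is unique, that the $\Theta_M$ are compatible as $M$ grows, and that $\alpha(g)^{-1}\Theta_Mg=\Theta_M$ for $g\in G_K(p)$. Their union is the required $\Theta$. Any isomorphism which induces $\alpha$ also induces $\phi$, so $\Theta$ is unique.
\end{proof}

\section{Function fields: Frobenius elements}\label{sec:frob}

For the rest of the paper, $K$ and $L$ are the function fields of smooth projective geometrically connected curves $X$ and $X'$ over finite fields. Let $\F_q$ be the constant field of $K$, and let $\ell$ be its characteristic. The constant field of $K(p)$ is the $\Z_p$-extension $\kappa=\F_q(\mu_{p^\infty})$ of $\F_q$. The letter $k$ denotes a finite extension of $\F_q$ in $\kappa$, and $Q$ denotes its order. In this section we prove the following result.

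\begin{theorem}\label{thm:frob}
We have $u_v=1$ for every place $v$ of $K$.
\end{theorem}

\subsection{A hypergeometric sheaf}

Put $Y=\PP^1_{\F_q}\setminus\{0,1,\infty\}$.

\begin{lemma}\label{lem:hyper}
There are a number field $E\subset\Qb$ and a continuous representation $\rho_0\colon\pi_1(Y)\to\SL_2(\Qb_p)$ with the following properties.
\begin{enumerate}
\item The image is a pro-$p$ group, and the geometric image is Zariski dense.
\item Inertia at $0$ acts non-trivially and unipotently. The eigenvalues of all inertia elements lie in $\mu_p$.
\item For every finite extension $k_1$ of $\F_q$ and every $t\in Y(k_1)$, the trace $a_t$ of the Frobenius element of $t$ over $k_1$ lies in $E$.
\item Let $\fr$ be a prime of degree one of $E$ above a prime $r\nmid2p\ell$. Then the $a_t$ are integral at $\fr$, and $t\mapsto a_t\bmod\fr$ maps $Y(k_1)$ onto $\F_r$ for all sufficiently large $k_1$.
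\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $\F_q^\times$ of order $p$. We use Katz's hypergeometric sheaf with parameters $(1,1;\chi,\chi^{-1})$ \cite[Theorem 8.4.2]{Katz}. It has rank two and is defined over the completion of $\Q(\mu_{p\ell})$ at each prime not above $\ell$, with a trace function independent of that prime. It is tame. Its local monodromies $\gamma_0$ and $\gamma_1$ at $0$ and $1$ are unipotent, and the one at $\infty$ has eigenvalues $\zeta^{\pm1}$, with $\zeta$ a primitive $p$-th root of unity.

The determinant is geometrically trivial. After a constant twist, and over a larger coefficient field $E$, it is trivial. This gives (3). The geometric image is generated by $\gamma_0$ and $\gamma_1$, and $\tr(\gamma_0\gamma_1)=\zeta+\zeta^{-1}$. In a suitable basis,
\[
\gamma_0=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\gamma_1=\begin{pmatrix}1&0\\ \zeta+\zeta^{-1}-2&1\end{pmatrix}.
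\]
This gives (2), and shows that the $p$-adic geometric image is Zariski dense and pro-$p$. So the semisimplified reduction modulo $p$ is geometrically trivial. A Frobenius element at $0$ conjugates $\gamma_0$ to $\gamma_0^q$, so its eigenvalues are $q^{\pm1/2}$ for some choice of square root. They are both congruent to $1$ or both congruent to $-1$. Twisting by a sign if necessary, we get (1).

Modulo $\fr$, the elements $\gamma_0$ and $\gamma_1$ are unipotent and $\tr(\gamma_0\gamma_1)\ne2$. They therefore generate $\SL_2(\F_r)$. Now (4) follows from the Chebotarev theorem over $k_1$.
\end{proof}

\subsection{Rationality and primitivity}

\begin{proof}[Proof of Theorem \ref{thm:frob}]
Enlarge $E$ so that it contains $\mu_p$ and a square root of the characteristic of $L$. Write $a_t=\lambda_t+\lambda_t^{-1}$. We will use the following observation. If $\lambda+\lambda^{-1}\in E$ and $\lambda$ is not a root of unity, then $E(\lambda^n)=E(\lambda)$ for all $n\ne0$. Moreover, the roots of unity of degree at most two over $E$ have bounded order.

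We may replace $K$ by a constant extension $Kk$ without changing $u_v$ or $E$. So we may assume that the residue field $k(v)$ is as large as we need. Given $t\in Y(k(v))$, choose a non-constant $f\in K$ with $f(v)=t$. The pullback $\rho=f^*\rho_0$ factors through $G_K(p)$. Put $\rho'=\rho\circ\alpha^{-1}$. This representation of $G_L$ is unramified almost everywhere, has trivial determinant, and is irreducible on every open subgroup. By Lafforgue's theorem \cite[Th\'eor\`eme VII.6]{Lafforgue}, its Frobenius traces lie in a number field. For corresponding unramified places $x$ and $w=\phi x$, let $\lambda_x^{\pm1}$ and $\lambda_w^{\pm1}$ be the Frobenius eigenvalues. They are algebraic principal units, and we can order them so that
\begin{equation}\label{eq:eigen}
\lambda_x=\lambda_w^{u_x}.
\end{equation}

\emph{Step 1: $u_v$ is rational.} By \eqref{eq:eigen} and Theorem \ref{thm:wald}, it suffices to show that the $\lambda_t$ obtained in this way generate a group of infinite rank. Let $E_1$ be generated over $E$ by finitely many of them. Choose a large prime $r$ which splits completely in $E_1$. By Lemma \ref{lem:hyper}(4), there is a $t$ such that $\lambda_t$ has order $r+1$ modulo a prime above $r$. Then $\lambda_t$ is not a root of unity and does not lie in $E_1$. By the observation, no non-zero power of it lies in $E_1$. This proves Step 1, for all places.

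\emph{Step 2: we can choose $f$ so that the traces of $\rho'$ lie in $E$.} Choose a finite set $S$ of places with $v\notin S$ such that $\phi S$ generates $\Pic(X')$. We require in addition that $f$ vanishes on $S$.

Let $\tau\in\Gal(\Qb/E)$. By Lafforgue's theorem there is a representation $\rho'^\tau$ of $G_L$ over $\Qb_p$ whose Frobenius traces are the images under $\tau$ of those of $\rho'$. We have $\tau\lambda_x=\lambda_x^{\pm1}$. By \eqref{eq:eigen} and Step 1, $\tau\lambda_w$ is the product of $\lambda_w^{\pm1}$ and a root of unity. The degree of this root of unity is bounded independently of $w$. Hence there is an $n\geq 1$ with $\tr\rho'(g^n)=\tr\rho'^\tau(g^n)$ for all Frobenius elements $g$, and so for all $g\in G_L$.

The $n$-th power map is dominant on the identity component of the Zariski closure of the image of $\rho'\oplus\rho'^\tau$. So $\rho'$ and $\rho'^\tau$ have the same trace on an open normal subgroup. By Schur's lemma, $\rho'^\tau\cong\rho'\ot\varepsilon$ for a character $\varepsilon$ with $\varepsilon^2=1$.

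The relation $\tr\rho'^\tau=\tau(\tr\rho')$ holds on the local Weil group at every place, ramified or not \cite[Th\'eor\`eme 9.8]{Deligne}. So $\varepsilon$ is trivial on each element of a local Weil group whose trace under $\rho'$ lies in $E^\times$. By Lemma \ref{lem:hyper}(2), this applies to all inertia elements. At $w\in\phi S$, inertia acts non-trivially and unipotently, so a Frobenius element has eigenvalues $(\mathrm Nw)^{\pm1/2}$ for some square root. Its trace lies in $E^\times$ as well. Thus $\varepsilon$ is everywhere unramified and trivial on $\phi S$. By class field theory, $\varepsilon=1$. This proves Step 2.

\emph{Step 3: $u_v=1$.} Write $u_v=a/b$ in lowest terms, and suppose that a prime $e$ divides $a$. Choose a large prime $r\equiv1\bmod e$ which splits completely in $E$, and a prime $\fr$ above it. Choose $t$ such that $a_t\equiv c+c^{-1}\bmod\fr$ for a generator $c$ of $\F_r^\times$. By Hensel's lemma, $E(\lambda_t)$ embeds into $E_\fr=\Q_r$, and $\lambda_t$ reduces to a generator of $\F_r^\times$. In particular, $\lambda_t$ is not a root of unity.

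Choose $f$ as in Step 2 and put $w=\phi v$. Then $\lambda_w^a=\lambda_t^b$ for a suitable ordering, so $E(\lambda_w)=E(\lambda_t)$ by the observation. Hence $\lambda_t^b$ is an $e$-th power in $\F_r^\times$, which is absurd. So $a=\pm1$, and by symmetry $b=\pm1$. Finally, $\mathrm Nv=(\mathrm Nw)^{u_v}$ excludes $u_v=-1$.
\end{proof}

\subsection{Kummer theory}\label{subsec:kummer}

By Theorem \ref{thm:frob}, $\phi$ preserves norms. So $K$ and $L$ have the same zeta function, and hence constant fields of the same order and the same genus $g$. We choose an isomorphism between the constant fields of $K(p)$ and $L(p)$, and regard both curves as curves over $\F_q\subset\kappa$. Let $J$ and $J'$ be their Jacobians.

The field corresponding to $Kk$ is $Lk$. Thus $\phi$ gives a degree-preserving bijection between the closed points of $X_k$ and $X'_k$, and between those of $X_\kappa$ and $X'_\kappa$. It commutes with $\Gal(\kappa/\F_q)$. We extend it linearly to divisors. The degrees of closed points over $\kappa$ are prime to $p$.

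Since $\alpha$ preserves the cyclotomic character, it induces an isomorphism
\[
\theta\colon\varprojlim_j\,(Kk)^\times/p^j=H^1(G_{Kk}(p),\Z_p(1))\longrightarrow\varprojlim_j\,(Lk)^\times/p^j .
\]
Let $N$ be a power of $p$ dividing $Q-1$. A class $f\in(Kk)^\times/N$ is then a character with values in $\mu_N\subset k^\times$. At a place $v$ where $f$ is a unit, its value on $\sigma_v$ is $\mathrm N_{k(v)/k}(f(v))^{(Q-1)/N}$. By Theorem \ref{thm:frob}, $\theta f$ has the same value on $\sigma_{\phi v}$.

\begin{lemma}\label{lem:iota}
There is $\iota\in\Z_p^\times$, independent of $k$, such that $\ord_{\phi v}(\theta f)=\iota\ord_v(f)$ for all $f$ and $v$. For $f\in(Kk)^\times$, the class of $\phi(\dv f)$ has order prime to $p$. If $R\,\phi(\dv f)=\dv h$ with $p\nmid R$, then $\theta f=c\,h^{\iota/R}$ for a constant $c$.
\end{lemma}

\begin{proof}
The map $\ord_v$ is given by restriction to the inertia group. So the first formula holds with a unit $\iota_v$ depending on $v$. Some function has as its divisor a non-zero multiple of $(\deg v_2)v_1-(\deg v_1)v_2$. The divisor of its image under $\theta$ has degree zero, which gives $\iota_{v_1}=\iota_{v_2}$. Compatibility with restriction shows that $\iota$ does not depend on $k$. The other assertions follow from the $p$-adic completion of the exact sequence
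\[
1\to k^\times\to(Lk)^\times\to\operatorname{Div}(X'_k)\to\Pic(X'_k)\to0 .\qedhere
\]
\end{proof}

If we change the identification of the constant fields by a power of the absolute Frobenius, then $\iota$ changes by the corresponding power of $\ell$.

For $z\in\kappa^\times$, let $[z]\in\mu_{p^\infty}$ be the $p$-primary component of $z$. Let $A$ and $Z$ be divisors of degree zero with disjoint supports on a curve over $\kappa$. Suppose that $RA=\dv h$ with $p\nmid R$. We define
\[
\langle A,Z\rangle=[h(Z)]^{1/R},
\]
where $h(Z)$ is the usual product of norms of values of $h$. We extend this pairing to divisors with coefficients in $\Z_{(p)}$. On $\PP^1$ it is symmetric by Weil reciprocity. For a finite map $f$ we have $\langle f^*C,Z\rangle=\langle C,f_*Z\rangle$. Taking for $N$ the $p$-part of $Q-1$ in the discussion above, we obtain
\begin{equation}\label{eq:pairing}
\langle A,Z\rangle=\langle\phi A,\phi Z\rangle^\iota .
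\end{equation}

\section{Function fields: linear equivalence}\label{sec:linear}

We keep the notation of Section \ref{subsec:kummer} and assume that $g\ge2$. This section is devoted to the following theorem.

\begin{theorem}\label{thm:finite}
The classes of the divisors $\phi A$, for $A$ principal on $X_\kappa$, form a finite subgroup of $J'(\kappa)$.
\end{theorem}

\subsection{Ordinary pairs}

\begin{definition}
Let $N$ be a power of $p$. A \emph{pair of order $N$} on a curve consists of a line bundle $\cL$ and a non-zero section $s$ of $\cL^N$. Its \emph{degree} is $\deg\cL$. For a power $q_1\equiv1\bmod N$ of $\ell$, let $\varphi$ be the endomorphism $e\mapsto s^{(q_1-1)/N}e^{q_1}$ of the sheaf $\cL^{-1}$. The pair is \emph{ordinary} if $\varphi$ is bijective on the cohomology of $\cL^{-1}$.
\end{definition}

This condition does not depend on $q_1$. It is unaffected by scaling $s$ and by algebraic extensions of the ground field. A pair on $X_k$ has a Kummer class $\chi_s=s/e^N\in(Kk)^\times/N$, where $e$ is any rational section of $\cL$. Conversely, let $D$ be an effective divisor. A class whose divisor is congruent to $D$ modulo $N$ is the Kummer class of a pair with $\dv s=D$.

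\begin{lemma}\label{lem:transport}
Let $(\cL,s)$ and $(\cL',s')$ be pairs of order $N$ on $X_k$ and $X'_k$ of the same positive degree. Assume that $\theta\chi_s=\chi_{s'}$ and that $\phi$ maps the zero set of $s$ onto that of $s'$. Then one pair is ordinary if and only if the other is.
\end{lemma}

\begin{proof}
Enlarge $k$ so that $N$ divides $Q-1$, and take $q_1=Q$. Then $\varphi$ is $k$-linear. We use the trace formula for a coherent sheaf with a Frobenius-linear endomorphism, see \cite[Fonctions $L$ mod $\ell^n$ et modulo $p$]{SGA} and \cite[Chapter 9]{BP}. Since $H^0(\cL^{-1})=0$, it reads
\[
\prod_{s(v)\ne0}\bigl(1-\chi_s(\sigma_v)T^{\deg v}\bigr)^{-1}=\det\bigl(1-T\varphi\mid H^1(X_k,\cL^{-1})\bigr)\quad\text{in }k[\![T]\!].
\]
So the pair is ordinary if and only if the left side has degree $g-1+\deg\cL$. The left side is the same for both pairs.
\end{proof}

\begin{lemma}\label{lem:add}
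Let $(\cL,s)$ be an ordinary pair of order $N$. Let $z$ be a section of a line bundle $\cA$ whose divisor $D$ is reduced and disjoint from $\dv s$. Then $(\cL\ot\cA,sz^N)$ is ordinary.
\end{lemma}

\begin{proof}
The operator $\varphi$ acts on the exact sequence $0\to\cL^{-1}(-D)\to\cL^{-1}\to\cL^{-1}|_D\to0$. On the first term it is the operator of the new pair. On the last term it is bijective.
\end{proof}

\subsection{A family of test pairs}

The construction in this subsection concerns a single curve; we state it for $X$. Put $n=6g$. Let $N_0$ be a large power of $p$. Fix an integer $a$ prime to $p$ with
\[
N_0/\ell<a<N_0/(\ell-1),
\]
and take $a=N_0-1$ if $\ell=2$. Let $\cT$ be the variety of triples $t=(\cM,B,D)$, where $\cM\in J$, the divisor $B$ is effective of degree $n$, and $D\in|\cM^{N_0}((\ell-1)B)|$. It is smooth and geometrically irreducible of dimension $\ell n$. A point $t$ defines a pair $(\cL_t,s_t)$ of order $N_0$ and degree $n$, with
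\[
\cL_t=\cM^a(B),\qquad\dv s_t=aD+(N_0-(\ell-1)a)B .
\]
For $\cP\in J$ put $\cN=\cL_t\ot\cP$. The $\ell$-th power map gives a semilinear map
\[
\Psi_{t,\cP}\colon H^1(\cN^{-1})\longrightarrow H^1(\cN^{-\ell}(D))
\]
between spaces of the same dimension.

\begin{proposition}\label{prop:separate}
If $N_0$ is large enough, there is a finite set $\Sigma\subset J(\kappa)$ with the following property. For every $\cP\in J(\kappa)\setminus\Sigma$ and every closed point $x$, there is $t\in\cT(\kappa)$ such that $(\cL_t,s_t)$ is ordinary, $s_t(x)\ne0$, and $\Psi_{t,\cP}$ is not bijective.
\end{proposition}

\begin{proof}
In the first three steps we work over the algebraic closure of $\kappa$.

\emph{Step 1: the ordinary locus is open and non-empty.} It is open because it is locally the non-vanishing locus of a determinant. By Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{Raynaud}, there is an effective divisor $\cR$ on $J$ such that the $\ell$-th power map $H^*(\cM)\to H^*(\cM^\ell)$ is bijective for $\cM\notin\cR$.

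The divisor $\cR$ contains $O(N_0^{2g-2})$ points of $J[N_0]$. To see this, fix a projective embedding of $J$, and choose a linear section $C$ of dimension one through $0$ with no component in $N_0\cR$. The number of these points is at most $\cR\cdot[N_0]^*C=N_0^{2g-2}\,\cR\cdot C$.

The order of $\ell$ modulo $N_0$ is less than $N_0$. So for large $N_0$ there is $\cM\in J[N_0]$ such that no $\cM^{-a\ell^j}$ lies in $\cR$. Then $\cM^a$, with a trivialisation of its $N_0$-th power, is an ordinary pair of degree zero. By Lemma \ref{lem:add}, the point $(\cM,B,(\ell-1)B)$ is ordinary for reduced $B$.

\emph{Step 2: there is an irreducible hypersurface $\cZ_\cP\subset\cT$ on which $\Psi_{t,\cP}$ is not bijective, and $s_t$ does not vanish at a given point $x$ for general $t\in\cZ_\cP$.} Under Serre duality, the transpose of $\Psi_{t,\cP}$ is the Cartier operator
\[
H^0(\omega\ot\cN^\ell(-D))\to H^0(\omega\ot\cN).
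\]
Since $H^1(\cN)=0$, the kernel of the Cartier operator on $H^0(\omega\ot\cN^\ell)$ is the space $V_\cN=dH^0(\cN^\ell)$ of exact forms, of dimension $(\ell-1)n$. So $\Psi_{t,\cP}$ fails to be bijective if and only if some non-zero $\eta\in V_\cN$ vanishes on $D$.

Suppose that $\ell=2$. The locally exact differentials form a line bundle $\mathcal B$ of degree $g-1$, and $\cN(-D)=\cM^{-1}\ot\cP$. We define $\cZ_\cP$ by the condition $H^0(\mathcal B\ot\cM^{-1}\ot\cP)\ne0$. A non-zero section gives an exact form vanishing on $2D$. This locus is the preimage of a classical theta divisor under $\cT\to J$, so it has the required properties.

Suppose that $\ell$ is odd. We let $\cZ_\cP$ be the whole locus where $\Psi_{t,\cP}$ is not bijective. It is locally defined by one equation, so its components have dimension at least $\ell n-1$. For $\eta$ as above, write $\dv\eta=D+R$. The effective divisor $R$ has degree $m=n+2g-2$, and the condition on the class of $D$ becomes
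\begin{equation}\label{eq:class}
\mathcal O(R)\cong\omega(B)\ot\cM^{\ell a-N_0}\ot\cP^\ell .
\end{equation}
Thus $\cZ_\cP$ is the image of the projective variety of quadruples $(\cM,R,B,[\eta])$ such that \eqref{eq:class} holds and $\eta\in V_\cN$ vanishes on $R$. For given $\cM$ and $R$, the divisor $B$ moves in a projective space of dimension $n-g$.

Since $\ell n-2m-2>2g-2$, we can prescribe a section of $\cN^\ell$ arbitrarily along any divisor of degree at most $2m+2$. So if $R=\sum_ie_ix_i$, vanishing on $R$ imposes exactly $\sum_i(e_i-\lfloor e_i/\ell\rfloor)$ conditions on $V_\cN$. This number is less than $\dim V_\cN$. It equals the number of points $x_i$ if $R$ is reduced, and is larger otherwise. Hence the quadruples with reduced $R$ form an irreducible variety of dimension
\[
g+m+(n-g)+((\ell-1)n-m-1)=\ell n-1,
\]
and the others form a set of smaller dimension. So $\cZ_\cP$ is an irreducible hypersurface. Finally, we can choose $R$ reduced, $R$ and $B$ disjoint from $x$, and $\eta$ vanishing on $R$ but not at $x$. Then $s_t(x)\ne0$.

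\emph{Step 3: a given hypersurface $\cZ$ equals $\cZ_\cP$ for only finitely many $\cP$.} Otherwise the closed set $\{\cP:\cZ\subset\cZ_\cP\}$ contains a complete curve $C$, and $\cZ=\cZ_\cP$ for all $\cP\in C$. Choose $t\notin\cZ$ with $D$ reduced. We claim that $\{\cP:t\in\cZ_\cP\}$ is either $J$ or the support of an ample divisor. This is clear for $\ell=2$. For odd $\ell$, let $\cE$ be the cokernel of $\cL_t^{-1}\to\mathrm{Fr}_*(\cL_t^{-\ell}(D))$, where $\mathrm{Fr}$ is the absolute Frobenius. It is a vector bundle with Euler characteristic zero, and our set is defined by $H^0(\cE\ot\cP^{-1})\ne0$. The claim then follows from \cite[Proposition 1.8.1]{Raynaud}. So the set meets $C$, which gives the contradiction $t\in\cZ$.

Now let $\Sigma$ be the set of $\cP\in J(\kappa)$ for which $\cZ_\cP$ contains no ordinary point. By Steps 1 and 3 it is finite. For $\cP\notin\Sigma$, the points $t$ that we want form a dense open subset of $\cZ_\cP$. This is a geometrically irreducible variety defined over a finite subfield of $\kappa$. It has a point over $\kappa$ by the Lang--Weil estimate.
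\end{proof}

\subsection{Twisting by random principal divisors}

Let $y$ and $z$ be sections of a line bundle $\cA$ on $X_k$. We put
\[
\delta(y,z)=\text{the class of }\phi(\dv y)-\phi(\dv z)\text{ in }J'(k),
\]
and $\delta(y,z)=0$ if $y$ or $z$ is zero. By Lemma \ref{lem:iota}, this class has order prime to $p$.

\begin{proposition}\label{prop:random}
There is a finite set $\Sigma\subset J'(\kappa)$ with the following property. Let $r\ge1$, let $\cA$ be a line bundle on $X_k$, and let $W\subset H^0(\cA)$ be one of the following subspaces:
\begin{enumerate}
\item[(i)] $W=H^0(\cA)$, where $\deg\cA>2g$;
\item[(ii)] $W=H^0(\cA(-x))$ for a closed point $x$, where $\deg\cA(-x)>2g$ and $r=1$.
\end{enumerate}
Choose $(y_i,z_i)\in W\times H^0(\cA)$ for $1\le i\le r$ independently and uniformly at random. For every $\cP\in J'(\kappa)\setminus\Sigma$, the probability that $\cP$ lies in the group generated by the $\delta(y_i,z_i)$ is at most $C/Q$. The constant $C$ depends on $r$ and $\deg\cA$, but not on $k$ or $\cP$.
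\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:separate} to $X'$, and take its set $\Sigma$. The powers of $\ell$ are dense in an open subgroup of $\Z_p^\times$. So, for large $N_0$, we can choose the identification of the constant fields in such a way that the least positive residue $a_1$ of $a/\iota$ modulo $N_0$ is less than $N_0/(\ell-1)$. This choice only replaces $X'$ by a Frobenius twist, and does not affect the assertion.

Let $t=(\cM,B',D')$ be a point as in Proposition \ref{prop:separate} for $\cP$, and for the point $\phi x$ in case (ii). Write $(\cL',s')$ for its pair. By Lemma \ref{lem:iota}, $\theta^{-1}\chi_{s'}$ is the Kummer class of a pair $(\cL,s)$ of order $N_0$ with
\[
\dv s=a_1\,\phi^{-1}D'+(N_0-(\ell-1)a_1)\,\phi^{-1}B' .
\]
This pair has degree $n$, so it is ordinary by Lemma \ref{lem:transport}. Both pairs are defined over some finite subfield of $\kappa$, which may be larger than $k$.

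Let $q_0$ be the least power of $\ell$ greater than one with $q_0\equiv1\bmod N_0$. For $\mathbf d\in\{0,\dots,q_0-1\}^r$, consider the semilinear endomorphism
\[
\Phi_{\mathbf d}\colon e\longmapsto s^{(q_0-1)/N_0}\prod_iy_i^{d_i}z_i^{q_0-1-d_i}\cdot e^{q_0}
\]
of $H^1((\cL\ot\cA^r)^{-1})$. In a fixed basis, $\prod_{\mathbf d}\det\Phi_{\mathbf d}$ is a polynomial in the $y_i$ and $z_i$, whose degree is bounded in terms of $r$ and $\deg\cA$. It is not the zero polynomial. Indeed, over the algebraic closure we can take $y_i=z_i$ such that $\prod_iz_i$ has a reduced divisor disjoint from $\dv s$, and apply Lemma \ref{lem:add}. By the Schwartz--Zippel lemma, all $\Phi_{\mathbf d}$ are bijective except with probability at most $C/Q$.

Assume now that all $\Phi_{\mathbf d}$ are bijective, and that $\cP=\sum_im_i\,\delta(y_i,z_i)$. We will derive a contradiction. From here on we enlarge $k$ freely.

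Let $N\ge N_0$ be a power of $p$ dividing $Q-1$, and let $0<c_i<N$. Consider the pair of order $N$ given by
\[
\cL_1=\cL\ot\cA^r,\qquad s_1=s^{N/N_0}\prod_iy_i^{c_i}z_i^{N-c_i}.
\]
Expand the numbers $c_i(Q-1)/N$ in base $q_0$. The numbers $(N-c_i)(Q-1)/N$ have the complementary digits. So the operator $\varphi$ of this pair, for $q_1=Q$, is a composite of operators $\Phi_{\mathbf d}$. Hence $(\cL_1,s_1)$ is ordinary.

Put $Y_i=\phi(\dv y_i)$, $Z_i=\phi(\dv z_i)$ and $Z=\sum_iZ_i$. Choose $R$ prime to $p$ with $R(Y_i-Z_i)=\dv h_i$ for all $i$. Take $N>\ell R$, and choose integers $c_i'$ with $0<c_i'<N/\ell$ and $c_i'\equiv Nm_i\bmod R$. Define $c_i$ by $\iota c_i\equiv c_i'\bmod N$.

Let $\cN=\cL'\ot\cP$ and $\cL_1'=\cN(Z)$. By the choice of the $c_i'$, there is a section $s_1'$ of $\cL_1'^N$ with
\[
\dv s_1'=(N/N_0)\dv s'+\sum_i\bigl(c_i'Y_i+(N-c_i')Z_i\bigr).
\]
Up to a constant, its Kummer class is $\chi_{s'}^{N/N_0}\prod_ih_i^{(c_i'-Nm_i)/R}$. By Lemma \ref{lem:iota}, this equals $\theta\chi_{s_1}$ after scaling $s_1'$. So $(\cL_1',s_1')$ is ordinary by Lemma \ref{lem:transport}.

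The inequalities $a/N_0>1/\ell$ and $c_i'/N<1/\ell$ give
\[
\frac{Q-1}{N}\dv s_1'\ \ge\ \frac Q\ell\bigl(D'+(\ell-1)Z\bigr).
\]
Therefore the bijective operator $\varphi$ of $(\cL_1',s_1')$ factors through the $\ell$-th power map
\[
H^1(\cN^{-1}(-Z))\longrightarrow H^1(\cN^{-\ell}(D'-Z)).
\]
This map is thus injective. Both sides have the same dimension, so it is surjective. Its target maps onto $H^1(\cN^{-\ell}(D'))$, and the composite factors through $\Psi_{t,\cP}$. So $\Psi_{t,\cP}$ is surjective, and hence bijective. This contradicts the choice of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $M\ge1$ be an integer which kills $\Sigma$. Fix a line bundle $\cA$ on $X_\kappa$ of degree greater than $2g$. For large $k$, let $\delta=\delta(y,z)$ for random $y,z\in H^0(X_k,\cA)$. We first show that $M\delta=0$ with probability tending to $1$ as $k$ grows.

For a prime $e$, let $\beta_e$ be the probability that $e$ divides the order of $M\delta$. Suppose that $e$ divides $M$. In the event in question, the group generated by $\delta$ contains an element of $J'[eM]$ which is not killed by $M$. There are finitely many such elements, and none lies in $\Sigma$. So $\beta_e=O(1/Q)$ by Proposition \ref{prop:random}.

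Suppose that $e\nmid M$ and $\beta_e>0$. In the event in question, choose a multiple $\epsilon$ of $\delta$ of order $e$. Take $2g+1$ independent samples $\epsilon_0,\dots,\epsilon_{2g}$, conditioned on this event. They are linearly dependent in $J'[e]$. By symmetry, $\epsilon_0$ lies in the span of the others with probability at least $1/(2g+1)$. So some fixed element $\cP$ of order $e$ lies in the span of $\epsilon_1,\dots,\epsilon_{2g}$ with at least this probability. Since $\cP\notin\Sigma$, Proposition \ref{prop:random} with $r=2g$ gives
\[
\beta_e^{2g}/(2g+1)\le C/Q .
\]
Only $O(\log Q)$ primes divide the order of $J'(k)$. Hence $M\delta\ne0$ has probability $O(Q^{-1/(2g)}\log Q)$.

It follows that there are classes $c_k(\cA)\in\Pic(X'_\kappa)$ such that $M\phi(\dv y)$ has class $c_k(\cA)$ with probability tending to $1$. Let $x$ be a closed point of $X_\kappa$. We apply case (ii) of Proposition \ref{prop:random} to the bundle $\cA(x)$. With probability tending to $1$, we have
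\[
M\delta=M\phi x+c_k(\cA)-c_k(\cA(x)).
\]
At most $M^{2g}$ values of $\delta$ solve this equation, so one of them is taken with probability at least $1/(2M^{2g})$. For large $k$ this value must lie in $\Sigma$, and so it is killed by $M$. Hence $M\phi x=c_k(\cA(x))-c_k(\cA)$ for all large $k$.

Adding one point at a time, we get $M\phi A=c_k(\cA(A))-c_k(\cA)$ for every effective divisor $A$ and all large $k$. The right side depends only on the class of $A$. So $\phi$ maps principal divisors into the finite group $J'[M]$.
\end{proof}

\section{Function fields: the additive structure}\label{sec:field}

We now complete the proof of Theorem \ref{thm:anabelian}. Until the final proof we assume that $g\ge2$. Let $\Gamma'\subset J'(\kappa)$ be the finite group of Theorem \ref{thm:finite}, and let $\Gamma\subset J(\kappa)$ be the one for $\alpha^{-1}$. As in \cite{Uchida2} and \cite{ST}, we work with functions whose polar divisor moves in a pencil.

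\subsection{Pencils}

We call $\cL\in\Pic^{g+1}(X)$ \emph{good} if the following conditions hold: $h^0(\cL\ot\gamma)=2$ for all $\gamma\in\Gamma$; the system $|\cL|$ has no base point; and no geometric member of $|\cL|$ has the form $eD$ with $e\ge2$. Each condition fails only on a proper closed subset. For the second, the line bundles of degree $g$ with $h^0\ge2$ form a set of dimension $g-2$. For the third, we have $(g+1)/e<g$. So the good bundles defined over $\kappa$ are Zariski dense. A good bundle defines a separable map $f\colon X_\kappa\to\PP^1_\kappa$, which we also call good.

We will use the following estimate. If $h$ is a non-constant function on a curve over $k$, then $[h(x)]$ takes a given value at no more than $(\deg h)\,Q/N(k)$ rational points $x$. Here $N(k)$ is the $p$-part of $Q-1$, which tends to infinity with $k$.

\begin{proposition}\label{prop:pencil}
Let $f$ be good. There are a separable map $f'\colon X'_\kappa\to\PP^1_\kappa$ of degree $g+1$ and a degree-preserving permutation $\pi$ of the closed points of $\PP^1_\kappa$ such that $f'\circ\phi=\pi\circ f$ and
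\[
\langle C,C_1\rangle=\langle\pi C,\pi C_1\rangle^\iota
\]
for all divisors $C$, $C_1$ of degree zero on $\PP^1_\kappa$ with disjoint supports.
\end{proposition}

\begin{proof}
The classes of the divisors $\phi f^*t$, for $t\in\PP^1(\kappa)$, lie in one coset of $\Gamma'$. So there is a class $\cL'$ which, for infinitely many $k$, is taken by at least $Q/|\Gamma'|$ points $t\in\PP^1(k)$. The map $\phi^{-1}$ sends $|\cL'|(k)$ into the union of the pencils $|\cL\ot\gamma|$. So this set has at most $|\Gamma|(Q+1)$ elements, and $h^0(\cL')=2$. The pencil $|\cL'|$ has disjoint members and reduced members. It therefore defines a separable map $f'$ of degree $g+1$. For the points $t$ just mentioned, we have $\phi f^*t=f'^*t'$ for some $t'\in\PP^1(k)$.

Let $Z$ be a divisor on $X_\kappa$ with $f_*Z=0$. Write $f'_*\phi Z=\dv h$. Let $t_1$ and $t_2$ be two of the points $t$, outside a fixed finite set. By \eqref{eq:pairing},
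\[
1=\langle f^*(t_1-t_2),Z\rangle=\langle t_1'-t_2',f'_*\phi Z\rangle^\iota=[h(t_1')/h(t_2')]^\iota .
\]
By the estimate above, $h$ is constant. So $f'_*\phi Z=0$. The converse follows in the same way. Applying this to $Z=(\deg v_2)v_1-(\deg v_1)v_2$, we obtain a permutation $\pi$ of the closed points with $f'\circ\phi=\pi\circ f$.

Define a linear map $\Pi$ on divisors with coefficients in $\Z_{(p)}$ by
\[
\Pi(t)=\frac{\deg t}{\deg\pi t}\,\pi t .
\]
Then $f'_*\phi=\Pi f_*$. Call $t$ \emph{regular} if $t$ is not a branch point of $f$ and $\pi t$ is not a branch point of $f'$. Almost all points are regular. For regular $t$ we have $\phi f^*t=f'^*\pi t$, since both sides are reduced with the same support. In particular, $\Pi t=\pi t$.

Every divisor $C_1$ on $\PP^1_\kappa$ has the form $f_*Z$, where $Z$ has coefficients in $\Z_{(p)}$ and is supported above $C_1$. So \eqref{eq:pairing} gives
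\begin{equation}\label{eq:line}
\langle C,C_1\rangle=\langle\Pi C,\Pi C_1\rangle^\iota\qquad\text{whenever }\phi f^*C=f'^*\Pi C .
\end{equation}
By the symmetry of the pairing on $\PP^1$, this identity holds if either $C$ or $C_1$ is supported on regular points.

Now let $C$ be any divisor of degree zero, and let $Z$ be supported above regular points outside $C$. Then
\[
\langle\phi f^*C,\phi Z\rangle^\iota=\langle C,f_*Z\rangle=\langle\Pi C,\Pi f_*Z\rangle^\iota=\langle f'^*\Pi C,\phi Z\rangle^\iota .
\]
Some multiple of $\phi f^*C-f'^*\Pi C$ by an integer prime to $p$ is the divisor of a function $h$. We have just seen that $[h(x)]$ is constant on almost all rational points of $X'_\kappa$. So $h$ is constant, and $\phi f^*C=f'^*\Pi C$. Hence \eqref{eq:line} holds for all $C$, and $\phi f^*t=f'^*\Pi t$ for all $t$.

It remains to show that $\pi$ preserves degrees. Since $f$ is good, the multiplicities of $f^*t$ have no common factor. The divisor $f'^*\pi t=(\deg\pi t/\deg t)\,\phi f^*t$ is integral, so $\deg t$ divides $\deg\pi t$. Let $k$ be a field of definition of $f$ and $f'$. Then $\pi$ commutes with $\Gal(\kappa/k)$, and induces a permutation of the closed points of $\PP^1_k$ which does not decrease degrees. There are finitely many closed points of each degree, so it preserves degrees.
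\end{proof}

\subsection{The projective line}

We use the following theorem of Carlitz \cite{Carlitz} and McConnel \cite{McConnel}. Let $\chi$ be a non-trivial character of $k^\times$, and let $\sigma$ be a permutation of $k$ with $\chi(\sigma x-\sigma y)=\chi(x-y)$ for all $x\ne y$. Then $\sigma x=bx^{\ell^j}+c$ for some $b$, $c$ and $j$. The passage to the normaliser below follows Lenstra \cite{Lenstra}.

\begin{proposition}\label{prop:mcconnel}
In Proposition \ref{prop:pencil} we can choose $f'$ so that there is an automorphism $\vartheta$ of the field $\kappa$ with $f'(\phi x)=\vartheta(f(x))$ for all $x\in X(\kappa)$.
\end{proposition}

\begin{proof}
After composing $f'$ with an automorphism of $\PP^1_\kappa$, we may assume that $\pi$ fixes $0$, $1$ and $\infty$. Taking $C=x-\infty$ and $C_1=y_1-y_2$, we see that $[y-x]/[\pi y-\pi x]^\iota$ does not depend on $y$. This expression is symmetric in $x$ and $y$, and equals $1$ at $(0,1)$. So it always equals $1$.

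Let $k$ be large, with $Q=\ell^m$. Put $\chi(z)=z^{(Q-1)/p}$ and $H=\ker\chi$. Then $\pi$ permutes $k$, and $\chi(y-x)=\chi(\pi y-\pi x)^\iota$. So $\pi$ normalises the group $\mathcal G$ of permutations of $k$ which preserve $\chi(y-x)$. This group contains the translations and the multiplications by $H$.

By the theorem just quoted, the normal subgroup $\mathcal G_1$ generated by the $m$-th powers in $\mathcal G$ consists of affine maps. It contains $H^m\neq 1$, and hence the commutators of $H^m$ with translations. So $\mathcal G_1=k\rtimes H_1$ with $H^m\subset H_1\subset k^\times$. The permutation $\pi$ normalises $\mathcal G_1$, its commutator subgroup $k$, and the stabiliser $H_1$ of $0$.

It follows that $\pi$ is additive and normalises the subring of $\End(k)$ generated by $H_1$. For large $k$ we have $|H^m|\ge(Q-1)/(pm)>\sqrt Q$, so this subring is $k$. Thus $\pi$ is semilinear. Since it fixes $1$, it is an automorphism of $k$. This holds for all large $k$, which proves the assertion.
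\end{proof}

\subsection{Construction of the isomorphism}

\begin{lemma}\label{lem:twist}
Let $f_1$ and $f_2$ be separable functions on a curve over $\kappa$, and let $\vartheta$ be an automorphism of $\kappa$. Let $P\in\kappa[z_1,z_2]$ be irreducible, with both partial derivatives non-zero. Suppose that $P(f_1(x),\vartheta(f_2(x)))=0$ for almost all rational points $x$. Then $\vartheta=1$ and $P(f_1,f_2)=0$.
\end{lemma}

\begin{proof}
On a large field $k$, write $\vartheta$ as the $\ell^j$-th power map with $\ell^{|j|}\le\sqrt Q$. Suppose that $j\ge0$. The function $P(f_1,f_2^{\ell^j})$ has degree $O(\sqrt Q)$ and at least $Q/2$ zeros, so it vanishes. If $j>0$, differentiation gives $\partial_1P(f_1,f_2^{\ell^j})\,df_1=0$. Then $P$ divides $\partial_1P$, which is impossible. If $j<0$, we raise the equation to the power $\ell^{-j}$ and interchange the variables, to get the same contradiction. So $j=0$ for all large $k$.
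\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anabelian} for function fields]
Assume first that $g\ge2$. Choose a good map $f_1$. There are finitely many fields $F$ with $\kappa(f_1)\subset F\subsetneq K\kappa$, and each has genus less than $g$. The line bundles pulled back from the corresponding curves lie in a proper closed subset of $\Pic^{g+1}(X)$. So there is a good map $f_2$ with $K\kappa=\kappa(f_1,f_2)$.

Let $f_i'$ and $\vartheta_i$ be given by Proposition \ref{prop:mcconnel}. Let $P'$ be the irreducible polynomial relating $f_1'$ and $f_2'$. Its partial derivatives are non-zero, because both functions are separable. Put $P=\vartheta_1^{-1}(P')$. Then
\[
P\bigl(f_1(x),\vartheta_1^{-1}\vartheta_2(f_2(x))\bigr)=0
\]
for almost all $x\in X(\kappa)$. By Lemma \ref{lem:twist}, $\vartheta_1=\vartheta_2$ and $P(f_1,f_2)=0$. Hence there is an embedding $K\kappa\to L\kappa$ which is $\vartheta_1$ on $\kappa$ and sends $f_i$ to $f_i'$. It is an isomorphism, since $f_1$ and $f_1'$ have the same degree. The map $(f_1,f_2)$ is birational onto its image, so this isomorphism agrees with $\phi$ at almost all rational places.

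Now let $g$ be arbitrary. The finite Galois extensions $M/K$ in $K(p)$ of genus at least two are cofinal. For each of them we have an isomorphism $\Theta_M\colon M\kappa\to M'\kappa$ which agrees with $\phi$ at almost all rational places.

Let $\Theta_1$ and $\Theta_2$ be two embeddings of one function field over $\kappa$ into another. Suppose that they map $\kappa$ onto $\kappa$, define finite separable extensions, and induce the same map on almost all rational places. For a separable function $h$, we apply Lemma \ref{lem:twist} to $\Theta_1h$, $\Theta_2h$ and $P=z_1-z_2$. It gives $\Theta_1h=\Theta_2h$. The separable functions generate the field, so $\Theta_1=\Theta_2$.

As for number fields, it follows that the $\Theta_M$ are unique and compatible, and that $\alpha(\sigma)^{-1}\Theta_M\sigma=\Theta_M$ for all $\sigma\in G_K(p)$. Their union is the required isomorphism $\Theta$. It is unique, because every isomorphism which induces $\alpha$ also induces $\phi$.
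\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Isomorphic fields have isomorphic cochain algebras. Conversely, a quasi-isomorphism gives $G_K(p)\cong G_L(p)$ by Theorem \ref{thm:algebra}. By Proposition \ref{prop:local}, $K$ and $L$ are both number fields or both function fields. In either case Theorem \ref{thm:anabelian} gives $K\cong L$.
\end{proof}

\end{document}
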